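\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bF}{\mathbf F}
\newcommand{\bL}{\mathbf L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\CU}{\mathcal U}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
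\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Invariant distributions on symmetric spaces]
{Convolution on Symmetric Spaces:\\ Proof of the polynomial conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kashiwara-Vergne theorem compares the convolution of invariant
distributions on a Lie group and on its Lie algebra. We study its
extension to an arbitrary symmetric pair $\fg=\fk\oplus\fp$. For
distributions with point support, we construct an algebra isomorphism
between $(\CU(\fg)/\CU(\fg)\fk)^{\fk}$ and $\CS(\fp)^{\fk}$. This proves
Duflo's conjecture for symmetric pairs, known as the polynomial
conjecture. For general germs, we show that a transfer of convolution
preserving asymptotic cones need not exist.
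\end{abstract}

\maketitle

\section{Introduction}

Invariant analysis on a Lie group is largely governed by invariant
analysis on its Lie algebra. Let $\eta$ be the pushforward of
distributions by the exponential map, corrected by the square root of
its Jacobian. Duflo \cite{du77} proved that $\eta$ respects the
convolution of invariant distributions supported at the origin.
Kashiwara and Vergne \cite{kv} conjectured the same for invariant germs,
under a condition on the asymptotic cones of their supports. This was
proved by Andler, Dvorsky and Sahi \cite{ads} when one factor has point
support, and by Andler, Sahi and Torossian \cite{ast} in general. The
stronger combinatorial conjecture of \cite{kv} was then settled by
Alekseev and Meinrenken \cite{am06}; see also \cite{at}.

A Lie group $G$ is the symmetric space $(G\times G)/G$. For other
symmetric spaces, even the statement for point supports has remained
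open. It asserts that the algebra of invariant differential operators on
$G/K$ is isomorphic to the algebra $\CS(\fp)^\fk$ of invariant operators
with constant coefficients on the tangent space $\fp$. This is the
symmetric case of a conjecture of Duflo \cite{du86}, and is called the
\emph{polynomial conjecture}; see \cite{ct}, and \cite[\S4]{gr} for a
more recent account.

The reductive case is due to Harish-Chandra and the solvable case to
Rouvi\`ere \cite{r86}. The conjecture is also known for the very
symmetric pairs of \cite{r86}, such as $\fg_\C/\fg_\R$ \cite{t02}; for
pairs with a non-degenerate invariant quadratic form which is invariant
\cite{t98} or anti-invariant \cite{am05} under the involution; and for
pairs with suitable stable polarizations \cite{t05}. For a general pair,
Torossian \cite{t93} constructed a homomorphism with values in
\emph{rational} functions, and Cattaneo and Torossian \cite{ct}
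described the product by means of Kontsevich graphs.

In this paper we prove the conjecture for all symmetric pairs. We also
show that the theorem of \cite{ast} on general germs does not extend to
all symmetric spaces.

We now state the results. Let $\fg$ be a finite dimensional Lie algebra
over a field $\bF$ of characteristic $0$, with an involution $\sigma$,
and let $\fk,\fp$ be the eigenspaces of $\sigma$ for $1,-1$. For a
character $\lambda$ of $\fk$ put
$\fk_\lambda=\{Z-\lambda(Z):Z\in\fk\}$ and
\[
\CD(\fg,\lambda)=\big(\CU(\fg)/\CU(\fg)\fk_\lambda\big)^\fk .
\]
For a real pair and connected $K$, this is the algebra of invariant
differential operators on the corresponding line bundle over $G/K$. Let
$\beta$ be the symmetrization map. Following Rouvi\`ere, put
\begin{equation}\label{eta}
q(X)=\det{}_\fp\Big(\frac{\sinh\ad X}{\ad X}\Big)^{1/2},\qquad
\eta(u)=\beta(q(\partial)u).
\end{equation}
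By the Poincar\'e-Birkhoff-Witt theorem, $\eta$ is a linear bijection
from $\CS(\fp)^\fk$ to $\CD(\fg,\lambda)$. In the group case it is
Duflo's map. In general it is not multiplicative, and we define a
product $\star$ on $\CS(\fp)^\fk$ by $\eta(u\star v)=\eta(u)\eta(v)$.

\begin{theorem}[Polynomial conjecture]\label{main}
Let $(\fg,\sigma)$ be any symmetric pair, and $\lambda$ a character of
$\fk$ vanishing on $[\fp,\fp\cap\rad\fg]$. There is a linear bijection
$T$ of $\CS(\fp)^\fk$ such that $T-1$ lowers degrees and
\[ T(u\star v)=T(u)\,T(v). \]
Thus $T\eta^{-1}:\CD(\fg,\lambda)\to\CS(\fp)^\fk$ is an isomorphism of
filtered algebras which preserves principal symbols.
\end{theorem}

The elements of $[\fg,\rad\fg]$ are $\ad$-nilpotent. So the theorem
applies to $\lambda=0$ and to all multiples of $\tr_\fp\ad$, that is, to
functions and to densities of any weight. Some condition on $\lambda$ is
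needed: if $\fg$ is a Heisenberg algebra with center $\fk$ and
$\lambda\ne0$, then $\CD(\fg,\lambda)$ is a Weyl algebra. The map $T$ is
given by formula (\ref{defT}), and is the identity in the group case.

One would like to go on to germs. For a germ $u$ of distribution at the
origin, the asymptotic cone $C_0[u]$ is the set of limits of sequences
$a_nx_n$, where $a_n>0$, $x_n\in\supp u$ and $x_n\to0$. In \cite{ast},
the map $\eta$ preserves these cones, and they determine which
convolutions are defined. The next result rules out any map with these
properties, whatever its formula, even when one factor has point
support.

\begin{theorem}\label{germs}
Let $G/K=SO_0(1,6)/SO_0(1,5)$. There is no linear bijection $\Theta$
from the complex $\fk$-invariant germs on $\fp$ to those on $G/K$ such
that $C_0[\Theta u]=C_0[u]$ for all $u$, and
$\Theta(u*v)=\Theta(u)*\Theta(v)$ whenever $v$ is supported at $0$.
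\end{theorem}

The proof of Theorem \ref{main} has two parts. The first is a reduction
to a semisimple pair over the field $\bF(\fp^*)$ of rational functions
on $\fp^*$. We write $V^\pm$ for the eigenspaces of $\sigma$ in a space
$V$.

\begin{theorem}\label{reduction}
Let $\lambda$ be as in Theorem \ref{main}, let $\bL=\bF(\fp^*)$, and let
$f\in\fp^*\otimes\bL$ be the tautological point. There are a
$\sigma$-stable subalgebra $\fb\subset\fg\otimes\bL$, a morphism
$\varpi$ of $\fb$ onto a semisimple symmetric pair $\fs$, a character
$\mu$ of $\fs^+$, a point $f_\fs\in(\fs^-)^*$, and a homomorphism
\[
(\CS(\fp)^\fk,\star)\longrightarrow(\CS(\fs^-)^{\fs^+},\star),
\qquad u\mapsto u_\fs,
\]
for the products attached to $\lambda$ and $\mu$, such that
\begin{equation}\label{slice}
u_\fs(f_\fs+\xi)=u(f+\tilde\xi)
\end{equation}
whenever $\xi\in(\fs^-)^*$ and $\tilde\xi\in\fp^*\otimes\bL$ restricts
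to $\xi\circ\varpi$ on $\fb^-$.
\end{theorem}

For a semisimple pair and a character $\mu$, the isomorphisms of
Harish-Chandra and Chevalley provide a map as in Theorem \ref{main},
which we denote by $T_\mu$. Hence $u\mapsto(T_\mu u_\fs)(f_\fs)$ is a
homomorphism into $\bF(\fp^*)$. The difficulty is to exclude poles,
since $\fs$ may degenerate along a hypersurface of $\fp^*$. The second
part of the proof is an estimate which holds uniformly for all
degenerations.

\begin{theorem}\label{estimate}
Let $\bL$ be an algebraically closed field with a non-trivial
non-archimedean absolute value, trivial on $\Q\subset\bL$, and let $\CO$
be its valuation ring. Let $\fs$ be a semisimple symmetric pair over
$\bL$. Let $\mu$ be a character of $\fs^+$ such that $|\mu(Z)|\le1$
whenever the eigenvalues of $\ad_\fs Z$ are algebraic numbers. Let
$\Lambda\subset\fs$ be any $\sigma$-stable $\CO$-lattice with
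$[\Lambda,\Lambda]\subset\Lambda$. Then, for all
$u\in\CS(\fs^-)^{\fs^+}$ and $f\in(\fs^-)^*$,
\[
|(T_\mu u)(f)|\le
\sup\{\,|u(f+\xi)| : \xi\in(\fs^-)^*,\ \xi(\Lambda^-)\subset\CO\,\}.
\]
\end{theorem}

Several ingredients are borrowed. The formula for $\star$ in Section 3
is Rouvi\`ere's \cite{r90,r14}. The chain of subalgebras in Section 4 is
that of Mackey theory, in the form given by Duflo \cite{du82}. Section 5
uses a theorem of Duistermaat \cite{dui} on the Iwasawa projection, and
the Kempf-Ness criterion \cite{kn}. We include proofs of the formal
versions of Rouvi\`ere's and Duistermaat's results that we need. Theorem
\ref{main} is deduced in Section 6, and Theorem \ref{germs} is proved in
Section 7.

We prove the polynomial conjecture as it is stated in \cite{ct}; we do
not compare $T\eta^{-1}$ with the homomorphism of \cite{t93}. We also
leave open Duflo's conjecture for other characters and for non-symmetric
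spaces, and the existence of a transfer of germs under weaker conditions
on supports.

\section{Preliminaries}

\subsection{Symmetric algebras}\label{kernels}
Let $E$ be a finite dimensional vector space. An element $u\in\CS(E)$ is
a polynomial on $E^*$. It is also a distribution at $0$ on $E$, paired
with formal series by $\langle u,\phi\rangle=(\partial_u\phi)(0)$; thus
$u(\xi)=\langle u,e^\xi\rangle$. A formal series $b$ on $E$ acts by
$\langle b(\partial)u,\phi\rangle=\langle u,b\phi\rangle$. When $E$ lies
in a Lie algebra, $\beta(u)=\langle u,e^X\rangle$.

A formal series $A$ on $E\times E$, called a \emph{kernel}, defines a
bilinear product
\[
\langle u\star_Av,\phi\rangle=\langle u\otimes v,A(X,Y)\phi(X+Y)\rangle .
\]
This is a bidifferential operator on $E^*$ with constant coefficients,
so the following two rules hold.
\begin{itemize}
\item[(R1)] If $A$ is invariant under translation of each variable by a
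subspace $N$, then $\star_A$ differentiates only along $N^\perp$. It
therefore defines a product of polynomials on each coset of $N^\perp$,
compatible with restriction.
\item[(R2)] If two polynomials on such a coset depend only on
$\xi|_{E'}$, for a subspace $E'\subset E$, then so does their product,
and it is computed with the kernel $A|_{E'\times E'}$.
\end{itemize}

\subsection{Nilpotency ideals}\label{nil}
For a subalgebra $\fc\subset\fg$, let $\fn(\fc)$ be the largest ideal of
$\fc$ whose elements act nilpotently on $\fg$. It consists of the
$X\in\fc$ such that $\ad X$ is in the radical of the associative algebra
generated by $1$ and $\ad\fc$ in $\End\fg$. It contains $[\fc,\rad\fc]$
(see \cite[\S\S4.3, 5.3]{bou}). Its formation commutes with
automorphisms and with extension of scalars.

\subsection{Characters}

\begin{lemma}\label{char}
Let $\lambda$ be as in Theorem \ref{main}. There is a character
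$\lambda_0$ of $\fk$, equal to $\lambda$ on $[\fp,\fp]$, with the
following property.
\begin{itemize}
\item[$(*)$] For every extension $\bL$ of $\bF$ and every
$Z\in\fk\otimes\bL$, the value $\lambda_0(Z)$ is a linear combination of
the eigenvalues of $\ad_\fg Z$, with coefficients algebraic over $\bF$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a $\sigma$-stable Levi factor $\fl$ \cite{taft}, and let
$\lambda_0$ be $\lambda$ composed with the projection $\fk\to\fl^+$. The
two characters agree on
$[\fp,\fp]=[\fl^-,\fl^-]+[\fp,\fp\cap\rad\fg]$. The Killing form of
$\fl$ is non-degenerate on $\fl^+$, so
$\lambda_0(Z)=\tr_{\fg/\rad\fg}(\ad Z_0\ad Z)$ for some $Z_0\in\fl^+$.
Since $\lambda_0$ is a character, $Z_0$ is central in $\fl^+$. The two
operators in the trace therefore commute, and can be triangularized
together.
\end{proof}

\section{General facts about the $\star$-product}

In this section the character $\lambda$ is arbitrary.

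\subsection{Integration by parts}
Let a Lie algebra $\fc$ act linearly on $E$. For a formal map
$a:E\to\fc$, let $\delta_a$ be the vector field $X\mapsto a(X)\cdot X$,
and put
\[ \tau_a(X)=\tr_\fc\big(Z\mapsto da_X(Z\cdot X)\big). \]

\begin{lemma}\label{parts}
If $w\in\CS(E)^\fc$ and $a(0)=0$, then for every formal series $\psi$
\[
\langle w,\psi\rangle=\Big\langle w,\
\exp\Big(\frac{e^{\delta_a}-1}{\delta_a}\tau_a\Big)\,
e^{\delta_a}\psi\Big\rangle .
\]
\end{lemma}

\begin{proof}
Write $a=\sum a^iZ_i$ in a basis of $\fc$. Then
$(\delta_a+\tau_a)\psi=\sum\delta_{Z_i}(a^i\psi)$ is annihilated by $w$.
The operator $\delta_a+\tau_a$ raises the order of vanishing at $0$, so
$\langle w,\psi\rangle=\langle w,e^{\delta_a+\tau_a}\psi\rangle$.
Differentiation in $t$ shows that
$e^{t(\delta_a+\tau_a)}\psi=
\exp(\int_0^te^{s\delta_a}\tau_a\,ds)\,e^{t\delta_a}\psi$.
\end{proof}

\subsection{Rouvi\`ere's formula}
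A \emph{graded module} is a finite dimensional $\fg$-module
$V=V^+\oplus V^-$ such that $\fk V^\pm\subset V^\pm$ and
$\fp V^\pm\subset V^\mp$. A series in two non-commuting variables $x,y$
is \emph{even} (resp.\ \emph{odd}) if all its terms have even (resp.\
odd) total degree.

\begin{proposition}[Rouvi\`ere]\label{rouviere}
There are an even associative series $\omega(x,y)$ without constant term
and an even Lie series $c(x,y)$, both with rational coefficients, with
the following property. For a graded module $V$ put
\[ A_V(X,Y)=\exp\tr_{V^+}\omega(X,Y),\qquad X,Y\in\fp. \]
Then, for every $(\fg,\sigma,\lambda)$, the product $\star$ on
$\CS(\fp)^\fk$ is given by the kernel $A_\fg\,e^{\lambda\circ c}$.
\end{proposition}

\begin{proof}
We have $e^xe^y=e^ze^{c_0}$, where $z=\frac12\log(e^xe^{2y}e^x)$ is an
odd Lie series with linear term $x+y$, and $c_0$ is an even Lie series.
Hence, for $u,v\in\CS(\fp)^\fk$ and modulo $\CU(\fg)\fk_\lambda$,
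\begin{equation}\label{step}
\beta(u)\beta(v)\equiv\big\langle u\otimes v,\
\exp\big(\tr_\fk\omega_0(\ad X,\ad Y)+\lambda(c_0(X,Y))\big)\,
e^{z(X,Y)}\big\rangle
\end{equation}
with $\omega_0=0$.

Suppose that (\ref{step}) holds for some $\omega_0,c_0,z$ with these
parities, and that $z-x-y$ starts in degree $n+1\ge3$. Write its first
term as $-[a_1,x]-[a_2,y]$, with Lie polynomials $a_1,a_2$ of even
degree $n$. Apply Lemma \ref{parts} to $\fk\times\fk$ acting on
$\fp\times\fp$, with $a=(a_1,a_2)$. The field $\delta_a$ acts on series
in $X,Y$ through the derivation $x\mapsto[a_1,x]$, $y\mapsto[a_2,y]$.
Also $\tau_a$ is the trace on $\fk$ of a universal associative
polynomial of degree $n$ in $\ad X,\ad Y$. We thus obtain (\ref{step})
with new universal series, changed only in degrees $\ge n$, for which
$z-x-y$ starts in degree $\ge n+3$. In the limit, $z=x+y$.

Passing from $\beta$ to $\eta$ multiplies the kernel by
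$q(X)q(Y)/q(X+Y)$. Now $\log q(X)$ is a universal linear combination of
the traces $\tr_\fp(\ad X)^{2m}=\tr_\fk(\ad X)^{2m}$, $m\ge1$. So this
factor can be absorbed in $\omega$.
\end{proof}

We fix $\omega$ and $c$ from now on. If $V$ is filtered by graded
submodules, then $A_V$ is the product of the kernels of the quotients.
Since $c(X,Y)\in[\fp,\fp]$, the product $\star$ depends only on the
restriction of $\lambda$ to $[\fp,\fp]$.

\subsection{Symplectic modules}
We call a graded module $W$ \emph{symplectic} if it has an invariant
symplectic form $\Omega$ for which $W^+$ and $W^-$ are isotropic. The
kernel of such a module has the same effect as a shift of the character.

\begin{proposition}\label{heis}
Let $W$ be a symplectic module and $\lambda'=\lambda-\frac12\tr_{W^-}$.
The kernels $A_\fg A_We^{\lambda\circ c}$ and
$A_\fg e^{\lambda'\circ c}$ define the same product on $\CS(\fp)^\fk$.
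\end{proposition}

\begin{proof}
Let $\fg'=\fg\ltimes(W\oplus\bF\zeta)$, with $\zeta$ central and
$[w,w']=\Omega(w,w')\zeta$. It is a symmetric pair, with
$\fk'=\fk\oplus W^+$ and $\fp'=\fp\oplus W^-\oplus\bF\zeta$. Extend
$\lambda$ by $0$ on $W^+$. The kernel of $(\fg',\lambda)$ is the pullback
of $A=A_\fg A_We^{\lambda\circ c}$ under $\fp'\to\fp$. The function $q$
of $\fg'$ is the pullback of $qq_W$, where
$q_W(X)=\det_{W^-}(\sinh X/X)^{1/2}$. We set $\zeta=1$ throughout.
Proposition \ref{rouviere} still applies, because invariants of
$\CS(\fp')/(\zeta-1)$ lift to $\CS(\fp')^{\fk'}$ by homogenization.

\smallskip\emph{The invariants.}
Let $\CW$ be the Weyl algebra of $W$, and identify $\CS^2(W)$ with a
subspace of $\CW$ by symmetrization. For $X\in\fg$, define
$Q_X\in\CS^2(W)$ by $[Q_X,w]=Xw$. If $X\in\fp$, then $Q_X=Q_X^++Q_X^-$
with $Q_X^\pm\in\CS^2(W^\pm)$. The algebra $\CS(\fp\oplus W^-)$ is the
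symmetric algebra on $W^-$ and the elements $X-Q_X^-$. The space $W^+$
annihilates the latter, and acts on $\CS(W^-)$ by all constant vector
fields. So the $\fk'$-invariants are the polynomials $\tilde u$ obtained
from $u\in\CS(\fp)^\fk$ by the substitution $X\mapsto X-Q_X^-$. One
recovers $u$ by setting $W^-=0$. By (R1),
\begin{equation}\label{tilde}
\tilde u\star\tilde v=(u\star_Av)^\sim,\qquad
\eta_{\fg'}(\tilde u)=\beta\big(((qq_W)(\partial)u)^\sim\big).
\end{equation}

\emph{The enveloping algebra.}
The assignments $X\mapsto X\otimes1+1\otimes Q_X$ and
$w\mapsto1\otimes w$ give the usual isomorphism
$\CU(\fg')/(\zeta-1)\simeq\CU(\fg)\otimes\CW$. For $Z\in\fk$ we have
$Q_Z\equiv\frac12\tr_{W^-}Z$ modulo $\CW W^+$. The quotient by the left
ideal generated by $\fk'_\lambda$ is therefore
\[
\big(\CU(\fg)/\CU(\fg)\fk_{\lambda'}\big)\otimes\CS(W^-).
\]
Its $W^+$-invariants have the form $D\otimes1$. Taking $D$ gives an
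algebra homomorphism $r:\CD(\fg',\lambda)\to\CD(\fg,\lambda')$. Let
$\epsilon:\CS(W^-)\to\bF$ be the constant term. Since
$\beta(\tilde u)=\langle\tilde u,e^{X+w}\rangle$, we get
\[
r(\beta(\tilde u))=\beta(j(\partial)u),\qquad
j(X)=\big\langle e^{-Q_X^-},\,\epsilon(e^{Q_X+w}\cdot1)\big\rangle,
\]
where the last pairing is in the variable $w\in W^-$. If $j=q_W^{-1}$,
then (\ref{tilde}) gives $r(\eta_{\fg'}(\tilde u))=\eta(u)$. Hence
$\eta(u\star_Av)=\eta(u)\eta(v)$ in $\CD(\fg,\lambda')$, which is the
assertion.

\smallskip\emph{Computation of $j$.}
The identity $j=q_W^{-1}$ is a form of Mehler's formula. Both sides are
formal series in $(Q_X^+,Q_X^-)\in\CS^2(W^+)\times\CS^2(W^-)$, and both
are multiplicative for orthogonal direct sums. Over an algebraic
closure, a generic pair $(Q_X^+,Q_X^-)$ is diagonal in dual bases. So we
may assume that $W^-=\bF b$, that $W^+$ is spanned by $\partial_b$, and
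that $Q_X=\frac12(\kappa b^2-\kappa'\partial_b^2)$. Then $X^2$ is the
scalar $\theta^2=\kappa\kappa'$. We have
$e^{t(Q_X+yb)}\cdot1=\exp(\frac12\alpha_2b^2+\alpha_1b+\alpha_0)$, where
the $\alpha_i$ vanish at $t=0$ and
\[
\dot\alpha_2=\kappa-\kappa'\alpha_2^2,\qquad
\dot\alpha_1=y-\kappa'\alpha_1\alpha_2,\qquad
\dot\alpha_0=-\tfrac12\kappa'(\alpha_2+\alpha_1^2).
\]
Thus $\alpha_2=\kappa\tanh(\theta t)/\theta$,
$\alpha_1=y\tanh(\theta t)/\theta$, and
\[
\epsilon(e^{Q_X+yb}\cdot1)=(\cosh\theta)^{-1/2}
\exp\Big(-\frac{\kappa'y^2}{2\theta^2}
\Big(1-\frac{\tanh\theta}\theta\Big)\Big).
\]
To obtain $j$ we apply $e^{-\kappa\partial_y^2/2}$ and set $y=0$. Since
$e^{s\partial_y^2/2}e^{s'y^2/2}|_{y=0}=(1-ss')^{-1/2}$, the result is
$(\cosh\theta)^{-1/2}(\tanh\theta/\theta)^{-1/2}
=(\sinh\theta/\theta)^{-1/2}$.
\end{proof}

\section{A reduction to semisimple pairs}

In this section we prove Theorem \ref{reduction}. Replacing $\lambda$ by
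$\lambda_0$ does not change $\star$, so we assume that $\lambda$ has
property $(*)$ of Lemma \ref{char}. In particular it vanishes on
$\ad$-nilpotent elements.

Let $\bL$ be an extension of $\bF$. We call $f\in\fp^*\otimes\bL$
\emph{generic} if its coordinates are algebraically independent over
$\bF$. Equivalently, $f$ is the image of the tautological point under an
embedding $\bF(\fp^*)\to\bL$. We fix such an $f$, extend it by $0$ on
$\fk$, and extend all scalars to $\bL$ without change of notation.

\subsection{The chain attached to $f$}
Put $\fg_0=\fg$, $\fm_{-1}=0$, and for $i\ge0$
\begin{align*}
\fn_i&=\fn(\fg_i),&
\fg_{i+1}&=\{X\in\fg_i: f([X,\fn_i])=0\},\\
\fm_i&=\fn_i\cap\fg_{i+1},&
\fz_i&=\{Y\in\fn_i: f([\fg_i,Y])=0\}.
\end{align*}
These spaces are $\sigma$-stable, since $f\circ\sigma=-f$. The space
$\fg_{i+1}$ is the stabilizer of $f|_{\fn_i}$ in $\fg_i$, so it is a
subalgebra. The space $\fm_i$ is an ideal of $\fg_{i+1}$ consisting of
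nilpotent elements, so $\fm_i\subset\fn_{i+1}$. It follows that
\[ \fm_{i-1}\subset\fz_i\subset\fm_i. \]
We also have
\begin{equation}\label{inter}
\fg_i\cap(\fn_0+\dots+\fn_{i-1})=\fm_{i-1}.
\end{equation}
Indeed, let $X=Y_0+\dots+Y_{i-1}\in\fg_i$ with $Y_j\in\fn_j$ and
$i\ge2$. Then $Y_0\in\fn_0\cap\fg_1\subset\fn_1$, so $Y_0$ can be
absorbed in $Y_1$. Repeating this gives $X\in\fn_{i-1}$.

The pairing $f([X,Y])$ on $\fg_i\times\fn_i$ is invariant under
$\fg_{i+1}$, and vanishes on elements of the same parity. Its left and
right kernels are $\fg_{i+1}$ and $\fz_i$. It induces a symplectic form
on $\fn_i/\fm_i$ and a perfect pairing
\begin{equation}\label{dual}
\fg_i/(\fn_i+\fg_{i+1})\ \times\ \fm_i/\fz_i\longrightarrow\bL .
\end{equation}

Choose $\ell$ with $\fg_{\ell+1}=\fg_\ell$, and put $\fh=\fg_\ell$ and
$\fn=\fn_\ell$. Then $\fn=\fm_\ell=\fz_\ell$ and $f([\fh,\fn])=0$. All
the spaces above are graded $\fh$-modules. The module
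\[
W=\bigoplus_{i<\ell}\Big(\fg_i/(\fn_i+\fg_{i+1})\ \oplus\
\fm_i/\fz_i\ \oplus\ \fn_i/\fm_i\Big)
\]
is symplectic. Put also $V=\bigoplus_{i\le\ell}\fz_i/\fm_{i-1}$. The
filtration
\[
\fg_0\supset\fn_0+\fg_1\supset\fg_1\supset\dots\supset\fh\supset
\fz_\ell\supset\fm_{\ell-1}\supset\dots\supset\fm_0\supset\fz_0\supset0
\]
has associated graded module
\begin{equation}\label{gr}
\operatorname{gr}\fg\simeq\fh/\fn\oplus W\oplus V.
\end{equation}

The next lemma is the only place where we use that $f$ is generic. Its
proof is the classical argument of Duflo and Vergne on regular linear
forms.

\begin{lemma}\label{generic}
We have $\fh^-V^+=0$ and $\fh^+V^-=0$. In particular $A_V=1$.
\end{lemma}

\begin{proof}
The chain commutes with field extensions. So the dimensions of the
$\fg_i$ are the same for all generic points. Let $\xi\in(\fg_i^-)^*$
vanish on $\fm_{i-1}^-$. By (\ref{inter}), we can extend $\xi$ to a form
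on $\fg$ vanishing on $\fk$ and on $\fn_0+\dots+\fn_{i-1}$. The point
$f+t\xi$, over $\bL(t)$, is generic, as one sees by setting $t=0$. It
gives the same $\fg_0,\dots,\fg_i$ as $f$. Hence the pairing
$(f+t\xi)([X,Y])$ on $\fg_i\times\fn_i$ has the same rank $r$ as at
$t=0$.

Let $X\in\fg_{i+1}$ and $Y\in\fz_i$. Take a minor of size $r$ which is
non-zero at $t=0$, and border it by $X$ and $Y$. The bordered minor
vanishes, and its coefficient of $t$ is a non-zero multiple of
$\xi([X,Y])$. So $\xi([X,Y])=0$. Since $\xi$ is arbitrary,
$[\fg_{i+1},\fz_i]^-\subset\fm_{i-1}$. Thus $\fh V\subset V^+$, and the
lemma follows by parity.
\end{proof}

\subsection{Restriction of invariants}
Put $A=A_\fg e^{\lambda\circ c}$, and consider the affine spaces
\[
B_i=\{\xi\in(\fg_i^-)^*:\xi=f\text{ on }\fm_{i-1}^-\},\qquad
B_i'=\{\xi\in(\fg_i^-)^*:\xi=f\text{ on }\fn_i^-\}.
\]
We have $B_0=\fp^*$ and $B_i'\subset B_i$. The coadjoint vector fields
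of $\fg_i^+$ are tangent to $B_i$, and those of $\fg_{i+1}^+$ are
tangent to $B_i'$. Restriction of linear forms is a surjective
$\fg_{i+1}^+$-equivariant map $B_i'\to B_{i+1}$.

The restriction of $A$ to $\fg_i^-\times\fg_i^-$ is invariant under
translations by $\fn_i^-$. Indeed, by \S\ref{nil}, an even word in
$\ad\fg_i^-$ with a letter in $\ad\fn_i^-$ is nilpotent, so it has trace
$0$ on $\fk$. An even Lie monomial with such a letter lies in
$\fn_i^+$, on which $\lambda$ vanishes. By (R1), $A$ defines products of
polynomials on $B_i$ and on $B_i'$.

\begin{lemma}\label{restrict}
Let $u_i$ be a $\fg_i^+$-invariant polynomial on $B_i$. Its restriction
to $B_i'$ is the pullback of a $\fg_{i+1}^+$-invariant polynomial
$u_{i+1}$ on $B_{i+1}$. The map $u_i\mapsto u_{i+1}$ respects the
products defined by $A$.
\end{lemma}

\begin{proof}
For $Z\in\fm_i^+$ we have $[Z,\fg_i^-]\subset\fn_i^-$. So the vector
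field of $Z$ is constant on $B_i'$, equal to $-f([Z,\cdot\,])$. By
(\ref{dual}), these vectors fill the annihilator of
$\fn_i^-+\fg_{i+1}^-$, which is the direction of the fibres of
$B_i'\to B_{i+1}$. Hence $u_i$ is constant on the fibres. Invariance of
$u_{i+1}$ follows from equivariance, and the last assertion from (R1)
and (R2).
\end{proof}

Starting from $u_0=u\in\CS(\fp)^\fk$, we obtain an $\fh^+$-invariant
polynomial $u_\fh=u_{\ell+1}$ on
$B=\{\xi\in(\fh^-)^*:\xi=f\text{ on }\fn^-\}$.

\subsection{The semisimple pair}
The space $\fn\cap\ker f$ contains $[\fh,\fn]$ and $\fn^+$, and is a
$\sigma$-stable ideal of $\fh$. Let $\bar\fh$ be the quotient and $\ft$
its radical. The image $\bar\fn$ of $\fn$ is central, has dimension at
most $1$, and lies in $\bar\fh^-$. By \S\ref{nil},
$[\bar\fh,\ft]\subset\bar\fn$. A Levi factor $\fs$ of $\bar\fh$
therefore acts nilpotently, hence trivially, on $\ft$. So
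\begin{equation}\label{split}
\bar\fh=\fs\oplus\ft,\qquad[\fs,\ft]=0,\qquad[\ft,\ft]\subset\ft^-.
\end{equation}
The algebra $\fs$ is the last term of the derived series of $\bar\fh$;
in particular it is canonical and $\sigma$-stable. It may be zero.

The form $f$ descends to $\bar\fh$; let $f_\fs$ and $f_\ft$ be its
restrictions to $\fs^-$ and $\ft^-$. The characters $\lambda$ and
$\tr_\fp\ad$ vanish on $\fn^+$, so they descend to $\bar\fh^+$. We put
\begin{equation}\label{defmu}
\mu=\lambda-\tfrac12\tr_\fp\ad,\qquad
u_\fs(\xi)=u_\fh(\xi,f_\ft)\quad(\xi\in(\fs^-)^*),
\end{equation}
and we also write $\mu$ for its restriction to $\fs^+$.

\subsection{End of proof of Theorem \ref{reduction}}
The $\fh$-module $\fh/\fn$ is the sum of $\fs$ and a trivial module. By
(\ref{gr}) and Lemma \ref{generic}, the restriction of $A$ to
$\fh^-\times\fh^-$ is $A_\fs A_We^{\lambda\circ c}$. Since $\fs^+$
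preserves the Killing form on $\fs^-$, its trace there is $0$. So the
same two facts give $\tr_{W^-}=\tr_\fp\ad$ on $\fh^+$.

We may assume that $\fn W=0$. Otherwise let $I=\fn^rW$, $r\ge1$, be the
last non-zero term of the sequence $\fn^jW$. It is a graded submodule,
and it is isotropic, because $\Omega(\fn W,I)=\Omega(W,\fn I)=0$.
Replace $W$ by the symplectic module
$(I\oplus W/I^\perp)\oplus I^\perp/I$, which has the same traces. The
first summand is annihilated by $\fn$, and we repeat the process with
the second.

Now $W$ is an $\bar\fh$-module, and $A_{\bar\fh}=A_\fs$. The space $B$
is either $(\bar\fh^-)^*$, or an affine hyperplane on which a central
element takes the value $1$. In both cases, invariant polynomials on $B$
extend to invariants in $\CS(\bar\fh^-)$. Apply Proposition \ref{heis}
to $\bar\fh$ and restrict to $B$ by (R1). We find that the product of
invariants on $B$ is also given by the kernel $A_\fs e^{\mu\circ c}$.

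By (\ref{split}), the $\ft$-component of $c(X,Y)$ lies in
$\ft^+\cap\ft^-=0$. So this kernel is pulled back from
$\fs^-\times\fs^-$, where it is the kernel of $(\fs,\mu)$. By (R1) and
Lemma \ref{restrict}, $u\mapsto u_\fs$ is a homomorphism.

Finally put $N=\fn_0+\dots+\fn_\ell$ and $\fb=\fh+N$. Since
$[\fg_j,\fn_i]\subset\fn_i$ for $j\ge i$, the space $\fb$ is a
subalgebra and $N$ is an ideal in it. By (\ref{inter}),
$\fb/N=\fh/\fn$. Let $\varpi$ be the resulting projection of $\fb$ onto
$\fs$. If $\tilde\xi$ extends $\xi\circ\varpi$, then $f+\tilde\xi$
agrees with $f$ on $N$, so its restriction to $\fg_i^-$ lies in $B_i'$
for all $i$. Hence $u(f+\tilde\xi)=u_\fh(f_\fs+\xi,f_\ft)$, which is
(\ref{slice}). \qed

\section{An estimate for the Harish-Chandra isomorphism}

In this section $\fs$ is a semisimple symmetric pair, and we write
$\fk=\fs^+$, $\fp=\fs^-$. We identify $\fp^*$ with $\fp$ by the Killing
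form $(\,,\,)$.

\subsection{The map $T_\mu$}\label{hc}
Suppose first that the field is algebraically closed. Choose a Cartan
subspace $\fa\subset\fp$ and a positive system of restricted roots. Let
$\fu$ be the sum of the positive root spaces, so that
$\fs=\fu\oplus\fa\oplus\fk$, and put $\rho=\frac12\tr_\fu\ad$ on $\fa$.
For $D\in\CU(\fs)$, define $D_\fa\in\CS(\fa)$ by
$D-D_\fa\in\fu\,\CU(\fs)+\CU(\fs)\fk_\mu$. We use three classical facts.
\begin{itemize}
\item The map $\gamma(D)=D_\fa(\,\cdot+\rho)$ is an algebra homomorphism
from $\CD(\fs,\mu)$ to the invariants of the restricted Weyl group in
$\CS(\fa)$.
\item Restriction to $\fa$ is an isomorphism from $\CS(\fp)^\fk$ onto
these invariants.
\item All choices of $(\fa,\fu)$ are conjugate under the connected group
with Lie algebra $\ad\fk$, and the union of the Cartan subspaces
contains a non-empty Zariski open subset of $\fp$.
\end{itemize}
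For the last two see \cite{kr}. For the first, over $\C$, see
\cite[Ch.~II, \S5]{hel} when $\mu=0$, and \cite{sh} or
\cite[Part~I, Ch.~5]{hs} when $\mu$ comes from a line bundle on the
Riemannian form. These $\mu$ are Zariski dense. Every semisimple pair is
defined over $\overline\Q$, and for elements $D=\eta(u)$ the assertion
consists of polynomial identities in $\mu$. So it holds for all $\mu$
and all algebraically closed fields of characteristic $0$.

Define $T_\mu u\in\CS(\fp)^\fk$ by $(T_\mu u)|_\fa=\gamma(\eta(u))$.
Then $T_\mu(u\star v)=T_\mu u\cdot T_\mu v$, and $T_\mu-1$ lowers
degrees. By the third fact, $T_\mu$ does not depend on $(\fa,\fu)$. By
Galois descent it is therefore defined over any field of characteristic
$0$, and it commutes with isomorphisms and field extensions.

\subsection{Notation}
Let $\bL,\CO,\mu,\Lambda$ be as in Theorem \ref{estimate}. A lattice is
the $\CO$-span of a basis. It defines a norm on each tensor space,
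namely the largest absolute value of a coefficient. As the residue field
is infinite, the right hand side in Theorem \ref{estimate} is
$\|u(f+\cdot)\|_\Lambda$. Both sides are continuous in $f$. So we may
assume that $f$ is an element $H$ of a Cartan subspace $\fa$.

Choose a form $\fs_0$ of $(\fs,\sigma,\fa)$ over
$\overline\Q\subset\bL$; it exists because Cartan subspaces are
conjugate. Let $\|\cdot\|_0$ be the norm defined by the lattice
$\fs_0\otimes\CO$. The absolute value is trivial on $\overline\Q$, and
$|\mu|\le1$ on $\fs_0^+$. Put $P=u(H+\cdot)$. Theorem \ref{estimate}
follows from the two inequalities
\begin{equation}\label{two}
|(T_\mu u)(H)|\le\|P\|_0\le\|P\|_\Lambda,
\end{equation}
which we prove in turn.

Choose a basis of $\fu$ consisting of root vectors $E_j\in\fs_0$, with
roots $\alpha_j$, such that the vectors $X_j=E_j-\sigma E_j$ are
orthonormal. Put $Z_j=E_j+\sigma E_j$. The $X_j$ form a basis of the
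orthogonal of $\fa$ in $\fp$. The $Z_j$ and the centralizer of $\fa$ in
$\fk$ span $\fk$. Let $H_j\in\fa$ correspond to $\alpha_j$, and let
$\pi:\fs\to\fa$ be the orthogonal projection; its kernel is
$\fu\oplus\fk$. For $H'\in\fa$ and $Y\in\fp$,
\begin{equation}\label{roots}
[H',Z_j]=\alpha_j(H')X_j,\qquad\pi([Z_j,Y])=y_jH_j,\quad
\text{where }y_j=(X_j,Y).
\end{equation}

\subsection{The Iwasawa projection}
For $X\in\fp$ write, in the formal group,
\[ e^X=e^{U(X)}e^{\Pi(X)}e^{C(X)}, \]
where $U,\Pi,C$ are formal series over $\overline\Q$ with values in
$\fu,\fa,\fk$. The linear term of $\Pi$ is $\pi$. The following is a
formal version of the theorem of Duistermaat \cite{dui}.

\begin{lemma}\label{duistermaat}
There are a continuous automorphism $\Phi$ of the algebra of formal
series on $\fp$ and a series $J$, both defined over $\overline\Q$, such
that $\Phi\Pi=\pi$ and $\langle u,\psi\rangle=\langle u,J\,\Phi\psi\rangle$
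for all $u\in\CS(\fp)^\fk$ and all $\psi$.
\end{lemma}

\begin{proof}
Define $\Pi'(Y)\in\fa$ by $e^Y\in\exp\fk\,\exp\fu\;e^{\Pi'(Y)}$. We
claim that
\begin{equation}\label{levi}
\Pi'(Y)-\pi(Y)=\pi([Z'(Y),Y])
\end{equation}
for a $\fk$-valued series $Z'$ with $Z'(0)=0$. Consider a monomial in
the $y_j$ and the coordinates on $\fa$, and let $S$ be the set of $j$
such that $y_j$ occurs in it. Let $\fl$ be the centralizer of
$\fa'=\bigcap_{j\in S}\ker\alpha_j$. The coefficient of the monomial can
be computed with $Y\in\fl\cap\fp$, and then the factorization of $e^Y$
takes place in $\fl$. For $H'\in\fa'$, the form $(H',\cdot)$ vanishes on
$[\fl,\fl]$, $\fk$ and $\fu$, so $(H',\Pi'(Y))=(H',Y)$. The coefficient
of our monomial in $\Pi'-\pi$ is thus orthogonal to $\fa'$, and is a
linear combination of the $H_j$, $j\in S$. Now (\ref{roots}) gives
(\ref{levi}), since $\Pi'-\pi$ vanishes to second order.

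Put $g=e^X$, $k=e^{C(X)}$ and $Y=\Ad(k)X$. Then
$e^Y=ke^{U(X)}e^{\Pi(X)}$, so $\Pi(X)=\Pi'(Y)$. Differentiating the
factorization of $g$ gives $d\Pi=\pi(\Ad(k)g^{-1}dg)$. Let $\CE$ be the
Euler vector field, and let $\delta_Z$ be the field $[Z(X),X]$, for a
$\fk$-valued series $Z$. On these two fields $g^{-1}dg$ takes the values
$X$ and $(e^{-\ad X}-1)Z$. Hence
\[
\CE\Pi=\pi(Y),\qquad
\delta_Z\Pi=\pi\Big(\Big[\Ad(k)\frac{\sinh\ad X}{\ad X}Z,\ Y\Big]\Big).
\]
Take $Z=\frac{\ad X}{\sinh\ad X}\Ad(k)^{-1}Z'(Y)$. Then $Z(0)=0$, and
(\ref{levi}) gives
\[ (\CE+\delta_Z)\Pi=\Pi. \]

The fields $\delta_a$ form a Lie algebra, and $[\CE,\delta_a]=n\delta_a$
if $a$ is homogeneous of degree $n$. Suppose that the first term of $Z$
has degree $n\ge1$, and write it as $na$. Then
$e^{\delta_a}(\CE+\delta_Z)e^{-\delta_a}=\CE+\delta_{Z''}$, where $Z''$
starts in degree $>n$. Continuing, we obtain a convergent product $\Phi$
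of such exponentials with $\Phi(\CE+\delta_Z)=\CE\Phi$. So
$\CE\Phi\Pi=\Phi\Pi$. This means that $\Phi\Pi$ is linear, hence equal
to $\pi$. Repeated use of Lemma \ref{parts} gives $J$.
\end{proof}

By the definition of $\gamma$ and the lemma,
\[
(T_\mu u)(H)
=\big\langle u,\ q\,e^{\rho(\Pi)+\mu(C)}e^{(H,\Pi)}\big\rangle
=\big\langle u,\ b\,e^{(H,\cdot)}\big\rangle=(b(\partial)P)(0),
\]
where $b=J\,\Phi(qe^{\rho(\Pi)+\mu(C)})$. In a basis of $\fs_0^-$, the
coefficients of $b$ are polynomials over $\overline\Q$ in values of
$\mu$ on $\fs_0^+$. So they lie in $\CO$. This proves the first
inequality in (\ref{two}).

\subsection{Comparison of lattices}
We prove the second inequality. We may assume that $\|P\|_0=1$. The
reduction of $P$ is then a non-zero polynomial over the residue field.
Let $R$ be its homogeneous component of highest degree, say $m$. It is
the reduction of the component $P_m$ of $P$. If $m=0$, then
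$\|P\|_\Lambda\ge|P(0)|=1$. So assume $m\ge1$.

\subsubsection{The leading term}
The invariance of $u$ says that $\delta_ZP=\partial_{[H,Z]}P$ for
$Z\in\fk$. So $\delta_ZR=0$ if $Z\in\fs_0^+$ centralizes $\fa$, and
\[ \delta_{Z_j}P=\alpha_j(H)\,\partial_{X_j}P. \]
Call $j$ \emph{small} if $|\alpha_j(H)|\le1$, and \emph{large}
otherwise. For small $j$, we reduce this identity and take terms of
degree $m$; this gives $\delta_{Z_j}R=0$. For large $j$, the identity
shows that $\|\partial_{X_j}P\|_0<1$, so $\partial_{X_j}R=0$.

Let $\fp'$ be spanned by $\fa$ and the $X_j$ with $j$ small, and let
$\fp''$ be spanned by the other $X_j$. We have shown that
$R\in\CS^m(\fp')$. If $|\alpha(H)|>1\ge|\alpha'(H)|$, then
$|(\alpha\pm\alpha')(H)|>1$. Therefore $[Z_j,\fp']\subset\fp''$ for
large $j$.

Embed in $\C$ the field generated over $\overline\Q$ by the coefficients
of $R$, and regard $R$ as a tensor on $\fs_\C=\fs_0\otimes\C$. Choose a
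real form $\fk_\R\oplus\fp_\R$ of $\fs_\C$ for which $\sigma$ is a
Cartan involution and $\fa_\C$ is defined over $\R$. Extend the positive
form $-(X,\sigma Y)$ to a Hermitian product $\langle\,|\,\rangle$ on
$\fs_\C$ and its tensor spaces. Then $\fp'$ and $\fp''$ are orthogonal.
For large $j$, the tensor $Z_j\cdot R$ lies in $\fp''\CS^{m-1}(\fp')$,
and so is orthogonal to $R$. The other elements of our spanning set of
$\fk$ annihilate $R$. Hence
\begin{equation}\label{moment}
\langle Z\cdot R\,|\,R\rangle=0\qquad\text{for all }Z\in\fk_\C.
\end{equation}

\subsubsection{Passing to the general linear group}
Define a linear map
\[
\iota:\CS^m(\fp)\to(\End\fs)^{\otimes m},\qquad
\iota(X^m)=(\ad X)^{\otimes m}.
\]
Let $(e_a)$ be an orthonormal basis of $\fp_\R$. The operators $\ad e_a$
are self-adjoint and orthonormal for the trace form. So, over $\C$, the
map $\iota$ is a $\fk_\C$-equivariant isometry. Write $R$ as a symmetric
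tensor $(R_{a_1\dots a_m})$, and put
\[
M_{ab}=\sum_{a_2,\dots,a_m}R_{aa_2\dots a_m}
\overline{R_{ba_2\dots a_m}},\qquad
Y=\sum_{a,b}M_{ab}[e_a,e_b]\in\fk_\C .
\]
The group $GL(\fs_\C)$ acts on $(\End\fs_\C)^{\otimes m}$ by
conjugation. For $S\in\End\fs_\C$,
\[
\langle S\cdot\iota R\,|\,\iota R\rangle
=m\sum_{a,b}M_{ab}\tr([S,\ad e_a]\ad e_b)=m\tr(S\ad Y).
\]
Taking $S=\ad Z$ and using (\ref{moment}), we get $(Z,Y)=0$ for all
$Z\in\fk_\C$. So $Y=0$, and
$\langle S\cdot\iota R\,|\,\iota R\rangle=0$ for \emph{all} $S$.

The theorem of Kempf and Ness \cite{kn} states that a vector with this
property has a closed orbit. Since $\iota R\ne0$, there is a
$GL$-invariant homogeneous polynomial $I$, of degree $d>0$, with
$I(\iota R)\ne0$. Such invariants are spanned by those with rational
coefficients in the matrix coordinates, so we take $I$ rational. Being
invariant, it has the same expression in every basis of $\fs$.

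We return to $\bL$. In a basis of $\fs_0$, the element $I(\iota P_m)$ is
seen to be integral, with reduction $I(\iota R)\neq0$. So
$|I(\iota P_m)|=1$. Now compute it in a basis of $\Lambda$. Since
$\ad\Lambda$ preserves $\Lambda$ and $\Q\subset\CO$, we obtain
\[
1=|I(\iota P_m)|\le\|\iota P_m\|_\Lambda^d\le\|P\|_\Lambda^d .
\]
This proves (\ref{two}), and Theorem \ref{estimate}. \qed

\section{Proof of Theorem \ref{main}}

We return to the notation of Section 4, and again assume that $\lambda$
has property $(*)$. Let $f$ be the tautological point over $\bF(\fp^*)$.
For $u\in\CS(\fp)^\fk$ define
\begin{equation}\label{defT}
Tu=(T_\mu u_\fs)(f_\fs)\in\bF(\fp^*).
\end{equation}
By Theorem \ref{reduction} and \S\ref{hc}, the map $T$ is linear and
$T(u\star v)=Tu\cdot Tv$. All our constructions commute with field
extensions. So, for any generic point $f'$, the right hand side of
(\ref{defT}) computed at $f'$ equals $(Tu)(f')$.

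\subsection{Absence of poles}
Let $p\in\CS(\fp)$ be an irreducible polynomial. Extend the $p$-adic
absolute value of $\bF(\fp^*)$ to an algebraic closure $\bL$, with
valuation ring $\CO$, and extend scalars to $\bL$. The ring $\CO$
contains the coordinates of $f$ and all elements algebraic over $\bF$.
Let $\fg_\CO$ be the lattice spanned by an $\bF$-basis of $\fg$, and put
\[ \fb_\CO=\fb\cap\fg_\CO,\qquad\Lambda=\varpi(\fb_\CO). \]
Finitely generated torsion-free $\CO$-modules are free. Hence $\fb_\CO$
is a direct summand of $\fg_\CO$, and $\Lambda$ is a lattice in $\fs$.
It is stable under $\sigma$ and under the bracket.

We check the hypothesis of Theorem \ref{estimate} on $\mu$. Suppose that
$Z\in\fs^+$ has algebraic numbers as eigenvalues on $\fs$. The same is
then true on every finite dimensional $\fs$-module, since weights are
rational combinations of roots. The composition factors of the
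$\fh$-module $\fg$ are annihilated by $\fn$, so they are $\fs$-modules.
Thus a lift of $Z$ to $\fh^+$ has algebraic numbers as eigenvalues on
$\fg$. By $(*)$ and (\ref{defmu}), $\mu(Z)$ is algebraic over $\bF$, and
$|\mu(Z)|\le1$.

Let $\xi\in(\fs^-)^*$ satisfy $\xi(\Lambda^-)\subset\CO$. Then
$\xi\circ\varpi$ is integral on $\fb_\CO^-$, and extends to a form
$\tilde\xi$ which is integral on $\fg_\CO^-$. Since $u$ has coefficients
in $\bF$, formula (\ref{slice}) gives
\[ u_\fs(f_\fs+\xi)=u(f+\tilde\xi)\in\CO . \]
Theorem \ref{estimate} now gives $|Tu|\le1$, so $p$ does not divide the
denominator of $Tu$. As $p$ is arbitrary, $Tu\in\CS(\fp)$.

\subsection{Invariance}
Let $Z\in\fk$. Over the field $\bF(\fp^*)((t))$, the automorphism
$a=e^{t\ad Z}$ of $\fg$ commutes with $\sigma$ and fixes $\lambda$ and
$u$. The point $f\circ a$ is generic, as one sees by setting $t=0$. The
automorphism $a$ carries the data attached to $f\circ a$ to those
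attached to $f$. Hence $(Tu)(f\circ a)=(Tu)(f)$. The coefficient of $t$
gives $Z\cdot Tu=0$. Thus $Tu\in\CS(\fp)^\fk$.

\subsection{Principal symbols}
Let $u$ be homogeneous of degree $d$. Write $T_\mu=\sum_{m\ge0}T^{(m)}$,
where $T^{(m)}$ is homogeneous of degree $-m$ and $T^{(0)}=1$. For
$t\in\bF^\times$, the generic point $tf$ gives the same
$\fb,\fs,\varpi,\mu$ as $f$. It replaces $f_\fs$ by $tf_\fs$ and, by
(\ref{slice}), $u_\fs(\xi)$ by $t^du_\fs(\xi/t)$. Therefore
\[
(Tu)(tf)=\sum_{m\ge0}t^{d-m}(T^{(m)}u_\fs)(f_\fs).
\]
The term $m=0$ is $t^du_\fs(f_\fs)=t^du(f)$. So $Tu-u$ has degree less
than $d$, and $T$ is a bijection of $\CS(\fp)^\fk$. The proof of Theorem
\ref{main} is complete. \qed

\subsection{The group case}
By (\ref{slice}) and (\ref{defT}), we have $T=1$ as soon as $T_\mu=1$
for the pair $\fs$. The map $\eta$ is then itself an isomorphism of
algebras. If $\fg$ is solvable, then $\fs=0$, and we recover
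Rouvi\`ere's isomorphism. If $\fg=\fg'\oplus\fg'$ and $\sigma$ exchanges
the factors, then each $\fg_i$ has the same form, and so does $\fs$.
In this case $\mu=0$. The equality $T_0=1$ is then the classical fact
that Duflo's map agrees with the Harish-Chandra isomorphism for a
semisimple Lie algebra. So we recover Duflo's theorem for every Lie
algebra.

\section{Proof of Theorem \ref{germs}}

The obstruction comes from Huygens' principle, which holds for only one
mass in Minkowski space, but for two masses in de Sitter space of
dimension $6$.

\subsection{Minkowski space}
Identify $\fp$ with $\R^6$, with the form
$Q(x)=x_0^2-x_1^2-\dots-x_5^2$ and its wave operator $\square$. Let
$\Gamma$ be the open forward cone. We use the Riesz distributions $R_a$
\cite{riesz}. They are invariant, entire in $a\in\C$, and supported in
$\overline\Gamma$. They satisfy $\square R_a=R_{a-2}$ and $R_0=\delta$.
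On $\Gamma$ they are given by $R_a=c_aQ^{(a-6)/2}$, where $c_2=c_4=0$
and $c_6\ne0$. For $\operatorname{Re}a$ large, $R_a$ is this function
extended by zero. In particular $R_2$ and $R_4$ are supported in
$\partial\Gamma$.

\begin{lemma}\label{flat}
If a germ $F$ satisfies $(\square-\nu)F=\delta$ and
$C_0[F]\subset\partial\Gamma$, then $\nu=0$.
\end{lemma}

\begin{proof}
The retarded fundamental solution of $\square-\nu$ is
$F_\nu=\sum_{j\ge0}\nu^jR_{2j+2}$. Near $0$, the difference $F-F_\nu$
solves the homogeneous equation and vanishes for $x_0<0$. By Holmgren's
theorem, $F=F_\nu$ near $0$. On $\Gamma$ we have
$F_\nu=\nu^2c_6+O(Q)$. If $\nu\ne0$, then $C_0[F]$ contains $\Gamma$.
\end{proof}

\subsection{De Sitter space}
Realize $G/K$ as $\{(z,y)\in\R\times\R^6:z^2-Q(y)=1\}$, with base point
$(1,0)$. Use the $K$-equivariant chart $x=y\sqrt{2/(z+1)}$, in which
$z=1+Q(x)/2$. We identify distributions with generalized functions by
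the invariant measure which agrees with $dx$ at the origin. On functions
of $Q=Q(x)$, the invariant wave operator is
\[
\Delta=(z^2-1)\partial_z^2+6z\partial_z
=\square+Q\partial_Q(Q\partial_Q+5),
\]
since $\square=4Q\partial_Q^2+12\partial_Q$ on such functions. It
follows that
\[ \Delta R_a=R_{a-2}+\tfrac14(a-6)(a+4)R_a \]
near $0$, first for $\operatorname{Re}a$ large and then for all $a$ by
analytic continuation. Taking $a=2$ and $a=4$, we obtain
\begin{equation}\label{huygens}
(\Delta+6)R_2=\delta,\qquad(\Delta+4)(R_2+2R_4)=\delta .
\end{equation}
(These two operators are the familiar factors of the Paneitz operator.)

\subsection{End of proof}
Suppose that $\Theta$ exists. A germ is supported at the origin exactly
when its asymptotic cone is contained in $\{0\}$. So $\Theta$ restricts
to an isomorphism between the convolution algebras $\C[\square]\delta$
and $\C[\Delta]\delta$ of invariant germs with point support. Hence
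$\Theta\delta=\delta$ and $\Theta(\square\delta)=(r\Delta+s)\delta$, for
constants $r\ne0$ and $s$. By multiplicativity,
$\Theta(\square u)=(r\Delta+s)\Theta u$ for every invariant germ $u$.

Apply $r^{-1}\Theta^{-1}$ to the two solutions in (\ref{huygens}). We
get fundamental solutions of $\square-(s-6r)$ and of $\square-(s-4r)$,
both with asymptotic cone in $\partial\Gamma$. Lemma \ref{flat} gives
$s-6r=s-4r=0$, which contradicts $r\ne0$. \qed

\end{document}
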